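\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fG}{\mathcal{G}}
\newcommand{\fK}{\mathcal{K}}
\newcommand{\fY}{\mathcal{Y}}
\newcommand{\fT}{\mathcal{T}}
\newcommand{\Tar}{\mathcal{B}_\Delta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gt}{\mathsf{t}}
\newcommand{\gu}{\mathsf{u}}
\newcommand{\gm}{\mathsf{m}}
\newcommand{\gE}{\mathsf{e}}
\newcommand{\gN}{\mathsf{n}}

\title{On the Finite Targets of Borel Forests}
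\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kechris and Marks asked for a characterization of the finite graphs that receive a Borel homomorphism from every $\Delta$-regular acyclic Borel graph. We show that for every $\Delta\geq 16$ no simple characterization exists: these finite graphs form a $\Sigma^1_2$-complete set. In particular, the problem is undecidable, and there is a finite graph for which its answer is independent of ZFC. The main step is a universality theorem: in the Borel context, every local problem on bounded degree forests, with arbitrary inputs, is equivalent to a single homomorphism problem on $\Delta$-regular forests.
\end{abstract}

\section{Introduction}

Descriptive combinatorics asks which problems of graph theory can be solved on infinite graphs by definable means (see \cite{KM20} for a survey). Regular forests are its standard testing ground. They have no finite obstructions to speak of, so any failure is a failure of definability. They are also where the subject meets factors of iid and the $\mathsf{LOCAL}$ model of distributed computing \cite{Ber23,BCG22}.

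We fix some terminology. All graphs are simple. A \emph{homomorphism} between graphs is a map of the vertex sets that sends edges to edges, so an $n$-coloring is a homomorphism to the complete graph $K_n$. A graph is \emph{Borel} if its vertex set is a standard Borel space and its edge relation is Borel. A \emph{Borel forest} is an acyclic Borel graph. This paper is about the set
\[
\Tar=\{H \text{ finite}: \text{every $\Delta$-regular Borel forest has a Borel homomorphism to } H\}.
\]
Kechris, Solecki and Todor\v{c}evi\'c \cite{KST} proved that $K_{\Delta+1}\in\Tar$, and Marks \cite{Mar16} used Borel determinacy to prove that $K_\Delta\notin\Tar$. Kechris and Marks \cite[Problem 8.12]{KM20} asked for a characterization of $\Tar$.

For $\Delta=2$ the answer is the class of non-bipartite graphs. For $\Delta>2$ the known results concern particular families of targets. Brandt, Chang, Greb\'ik, Grunau, Rozho\v{n} and Vidny\'anszky \cite{BCG24} combined Marks' games with their homomorphism graphs to exclude all \emph{almost $\Delta$-colorable} graphs, some of which have chromatic number $2\Delta-2$. They asked exactly which graphs this method can handle. Cs\'oka and Vidny\'anszky \cite{CV} excluded graphs of arbitrarily large chromatic number using entropy. Weilacher \cite{WeiK} did the same with hyperfinite forests, and showed that $\Tar$ contains graphs of arbitrarily large odd girth. He pointed out that it is not even known whether the problem is decidable.

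\subsection*{Results}

We settle the problem, in the negative, for all $\Delta\geq16$. The method does not reach the degrees $3\leq\Delta\leq15$, which remain open.

Our starting point is that homomorphism problems look much weaker than general \emph{local problems}, also called LCLs (see Section~\ref{s:prel}). They have no inputs. They also cannot require a vertex to have neighbors of different kinds, since a homomorphism may fold the tree. We show that neither restriction matters.

\begin{theorem}\label{t:universal}
Let $\Delta\geq16$. Given a local problem $\Pi$ on forests of any bounded degree, with inputs, one can compute a finite graph $H$ such that
\[
\text{every instance of $\Pi$ has a Borel solution}\iff H\in\Tar .
\]
Moreover, $H$ contains $K_{\Delta-1}$ and $\chi(H)\leq\Delta+1$.
\end{theorem}

Here is the idea. Marks' games allow us to prescribe, for each unused edge at a vertex, an independent set that the vertex avoids. Iterating this along a finite tree, we can force a vertex to pass what we call a \emph{test}. Tests play the role of input symbols, but they are useless if one vertex can pass many of them at once. The heart of the paper is the construction of arbitrarily many tests that can be made mutually exclusive on every $\Delta$-regular Borel forest. A vertex that passes $\Delta-3$ such tests through its neighbors has only three edges left, and this rules out folding.

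\paragraph{a) Complexity.} We identify finite graphs with natural numbers and use computable many-one reductions.

\begin{theorem}\label{t:main}
For every $\Delta\geq16$ the set $\Tar$ is $\Sigma^1_2$-complete.
\end{theorem}

Thus the definition of $\Tar$ is as simple as any characterization can be. Membership is not equivalent to any decidable, arithmetical or even $\Pi^1_2$ condition. In particular, no system of effectively checkable finite certificates, such as almost $\Delta$-colorability, can account for all the graphs outside $\Tar$.

The $\mathbf{\Sigma}^1_2$-completeness theorems of \cite{TV21,BCG24} fix the target and vary the Borel graph, so their complexity is carried by an infinite object. In Theorem~\ref{t:main} the input is a finite graph. Gao, Jackson, Krohne and Seward \cite{GJKS} proved undecidability for \emph{continuous} homomorphisms from the free part of the $\Z^2$-shift, where the geometry of the plane is available. On trees, constant-time solvability of local problems was recently shown to be undecidable \cite{Const}.

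\paragraph{b) Independence.} The reduction is explicit and is verified in ZFC.

\begin{corollary}\label{c:zfc}
Let $\Delta\geq16$. For every $\Sigma^1_2$ sentence $\psi$ there is a finite graph $H$ such that ZFC proves $\psi\leftrightarrow H\in\Tar$. In particular, if ZFC is consistent, then there is a finite graph $H$ for which ZFC does not decide whether $H\in\Tar$.
\end{corollary}

For example, there is a finite graph that belongs to $\Tar$ if and only if ZFC has a transitive model with a supercompact cardinal.

\paragraph{c) Borel versus measurable.} The relationship between Borel and factor of iid homomorphisms was raised in \cite{BCG24}. For large $\Delta$, all of the complexity in Theorem~\ref{t:main} is invisible to measure.

\begin{corollary}\label{c:measure}
Let $\Delta$ be sufficiently large. Then $\Tar$ remains $\Sigma^1_2$-hard on a decidable class of finite graphs, each of which receives a $\mu$-measurable homomorphism from every $\Delta$-regular Borel forest, for every Borel probability measure $\mu$.
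\end{corollary}

\paragraph{Roadmap.} Section~\ref{s:prel} contains definitions and standard tools. In Section~\ref{s:tests} we introduce tests and show that they can be made exclusive. Section~\ref{s:marks} gives the version of Marks' technique that forces tests to be passed. The results above are proved in Section~\ref{s:app}, and Section~\ref{s:remarks} lists some open problems.

\section{Preliminaries}\label{s:prel}

We follow \cite{Kec95,Mos09} for descriptive set theory. We write $[n]=\{1,\dots,n\}$, and $\chi_B$ for the Borel chromatic number.

A Borel graph with degrees at most $d$ has a Borel $(d+1)$-coloring \cite{KST}. We use two standard consequences for Borel graphs of bounded degree. First, for every $r$ there is a Borel maximal set of vertices at pairwise distance more than $r$. Second, every Borel partial $k$-coloring extends to a Borel \emph{maximal} one, in which each uncolored vertex has neighbors of all $k$ colors. We also need the following bound.

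\begin{theorem}[Chen \cite{Chen}]\label{t:chen}
A Borel graph generated by $n$ bounded-to-one Borel functions has a Borel $(2n+1)$-coloring.
\end{theorem}

In particular, this applies to a bounded degree Borel graph whose edges can be charged to their endpoints, in a Borel way, so that each vertex is charged at most $n$ times. The classical bound $3^n$ from \cite{KST} would serve equally well, with $88$ in place of $16$ in our results.

\paragraph{Local problems.} A \emph{local problem} $\Pi$ consists of a degree bound $d\geq1$, nonempty finite sets $\Sigma$ of \emph{inputs} and $O$ of \emph{outputs}, and a set of allowed stars, in the following sense. An \emph{instance} is a Borel forest with degrees at most $d$, a Borel assignment of inputs to its vertices, and a Borel \emph{port numbering}. The latter assigns to each pair of adjacent vertices a port $p(x,y)\in[d]$, injectively in $y$ for each $x$. Given an assignment of outputs to the vertices, the \emph{star} of $x$ consists of the input and the output of $x$, together with the tuples
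\[
\big(p(x,y),\ p(y,x),\ \text{input of }y,\ \text{output of }y\big)
\]
for all neighbors $y$ of $x$. A \emph{solution} is an assignment of outputs for which all stars are allowed. We call $\Pi$ \emph{Borel solvable} if every instance has a Borel solution.

\paragraph{Patterns.} It is convenient to describe target graphs indirectly. A \emph{pattern} over a finite set $C$ is a finite tree $F$ with a set $C_v\subseteq C$ for each vertex $v$. A labeling $c:V(\fG)\to C$ \emph{contains} $F$ if there is a homomorphism $g:F\to\fG$ with $c(g(v))\in C_v$ for all $v$. Otherwise it \emph{avoids} $F$. Note that $g$ need not be injective. The next lemma is a form of tree duality \cite{FV,NT}.

\begin{lemma}\label{l:dual}
Given $\Delta$ and finitely many patterns over $C$, one can compute a finite graph $H$ with $\chi(H)\leq\Delta+1$ and the following property. A Borel graph with degrees at most $\Delta$ has a Borel homomorphism to $H$ if and only if it has a Borel $C$-labeling that avoids all the patterns.
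\end{lemma}

\begin{proof}
Take the patterns to be disjoint and choose a root in each. A vertex of $H$ is a tuple $(c,W,W',k)$, where $c\in C$, $k\in[\Delta+1]$, and $W,W'$ are sets of vertices of the patterns. We require that $W$ contains no root, and that $v\in W$ whenever $c\in C_v$ and all children of $v$ are in $W'$. Two vertices $(c_1,W_1,W_1',k_1)$ and $(c_2,W_2,W_2',k_2)$ are adjacent if $k_1\neq k_2$, $W_1\subseteq W_2'$ and $W_2\subseteq W_1'$.

Given a homomorphism to $H$, label each vertex by the first coordinate of its image. If $g$ witnessed that this labeling contains a pattern, then induction from the leaves would give $v\in W(g(v))$ for all $v$. This is impossible for the root.

Conversely, let $c$ avoid the patterns. Let $W(x)$ be the set of those $v$ for which the subtree of descendants of $v$ has a homomorphism respecting the labels and sending $v$ to $x$. Let $W'(x)$ be the union of $W(y)$ over the neighbors $y$ of $x$, and let $k$ be a Borel $(\Delta+1)$-coloring. Then $(c,W,W',k)$ is a Borel homomorphism to $H$.
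\end{proof}

\section{Tests}\label{s:tests}

From now on $\Delta\geq16$. Fix disjoint index sets $J_0=[\Delta]$, $J_1$ and $J_2$ with $|J_1|=|J_2|=\Delta-1$, and let $J$ be their union. A \emph{frame} on a Borel graph is a family $(I_j)_{j\in J}$ of Borel independent sets.

\begin{definition}
\emph{Tests}, and what it means to \emph{pass} them with respect to a frame, are defined recursively.
\begin{itemize}
\item If $S\subseteq J$ and $|S|\leq\Delta-1$, then $\langle S\rangle$ is a test. A vertex passes it if it lies in no $I_j$ with $j\in S$.
\item If $\fT$ is a nonempty set of at most $\Delta-1$ tests, then $[\fT]$ is a test. A vertex passes it if each test in $\fT$ is passed by one of its neighbors.
\end{itemize}
\end{definition}

We view a test as a finite rooted tree whose leaves are labeled by subsets of $J$. A vertex $x$ passes it exactly when this tree has a homomorphism that sends the root to $x$ and each leaf labeled $S$ outside $\bigcup_{j\in S}I_j$. The goal of this section is the following theorem.

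\begin{theorem}\label{t:tests}
Given $m$, one can compute a set $\fT$ of at least $m$ tests, each having a leaf $\langle J_1\rangle$, such that every $\Delta$-regular Borel forest has a frame with the following properties.
\begin{enumerate}
\item No vertex passes two tests from $\fT$.
\item If $U$ is the set of vertices that pass a test from $\fT$, then every vertex of $U$ has at most one neighbor in $U$.
\end{enumerate}
\end{theorem}

The number of exclusive tests can be increased by a counting argument once we have $\Delta+2$ of them. A $\Delta$-coloring of all but a sparse set of vertices provides $\Delta$. To make room for two more, we first improve the coloring.

\subsection{Colorings with few saturated vertices}

Let $\fG$ be a $\Delta$-regular Borel forest, let $D\subseteq V(\fG)$, and let $c$ be a $\Delta$-coloring of $\fG-D$. Put $S_0=V(\fG)\setminus D$. Let $S_{k+1}$ be the set of those $x\in S_0$ that have a neighbor in $S_k$ of each color other than $c(x)$. By induction, $S_0\supseteq S_1\supseteq\cdots$.

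\begin{lemma}\label{l:saturated}
There are a Borel set $D$ of vertices at pairwise distance more than $12$ and a Borel $\Delta$-coloring $c$ of $\fG-D$ such that $\chi_B(\fG\restriction S_3)\leq9$.
\end{lemma}

\begin{proof}
Let $D$ be a Borel maximal set of vertices at pairwise distance more than $12$. Greedily color the vertices at distance $12$ from $D$, then those at distance $11$, and so on down to $1$. When a vertex is colored it still has an uncolored neighbor, so $\Delta$ colors suffice.

We now modify this coloring by exchanging the colors at the two ends of some edges. Along the way some vertices receive a \emph{tag} from $[\Delta]$, which is never changed. We maintain the following invariant:
\begin{equation}\label{e:tag}
\text{if $w$ has tag $i$, then neither $w$ nor any neighbor of $w$ has color $i$.}
\end{equation}
Say that $w$ \emph{depends} on a colored neighbor $u$ if $u$ is the only neighbor of $w$ with color $c(u)$. An edge $uv$ with colored endpoints is \emph{swappable} if
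\begin{enumerate}
\item[(S1)] $u$ and $v$ depend on each other,
\item[(S2)] each of $u$ and $v$ has at least three neighbors that depend on it,
\item[(S3)] no neighbor of $u$ has tag $c(v)$, and no neighbor of $v$ has tag $c(u)$,
\item[(S4)] neither $u$ nor $v$ has changed its color before.
\end{enumerate}
To \emph{swap} such an edge, give the tag $c(u)$ to each untagged vertex other than $v$ that depends on $u$, do the same with $u$ and $v$ interchanged, and then exchange the colors of $u$ and $v$. The coloring stays proper by (S1). The invariant \eqref{e:tag} holds for the new tags because $\fG$ has no triangles. It persists for the old tags by (S3), since the set of colors on the closed neighborhood of $u$, or of $v$, does not change. By (S2), each of $u$ and $v$ now has at least two tagged neighbors.

Partition the edges into finitely many Borel classes so that distinct edges in one class are at distance more than $5$. Go through the classes once, each time swapping all the edges of the current class that are swappable. Let $c$ be the final coloring, and define the sets $S_k$ from it.

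By \eqref{e:tag}, no vertex of $S_1$ is tagged. So a vertex of $S_2$ has at most one tagged neighbor, and therefore never changed its color. For $u\in S_3$ choose, in a Borel way, $\Delta-1$ neighbors in $S_2$ with distinct colors, and call them the \emph{regular} neighbors of $u$. Let $e(u)$ be the remaining neighbor. By (S4), $e(u)$ has at most two colors during the whole process.

We charge each edge $uv$ of $\fG\restriction S_3$ to one of its endpoints. Suppose first that at some time one endpoint, say $u$, does not depend on the other. Then charge the edge to $u$. In this case either $v=e(u)$, or $v$ is regular and $e(u)$ has color $c(v)$ at some time. If $e(u)\in S_3$, then $e(u)$ only ever has one color. Hence $u$ is charged at most twice in this way.

Call the other edges of $\fG\restriction S_3$ \emph{stable}. A stable edge satisfies (S1) and (S4) at all times and was not swapped. So when its class was considered, (S2) or (S3) failed at one of its endpoints $u$. Charge it to $u$. If (S2) ever fails at $u$, then $u$ lies on at most two stable edges. If (S3) fails at $u$ for the edge $uv$, then the tagged neighbor is $e(u)$, and $v$ is the regular neighbor whose color is that tag. Either way, at most two stable edges are charged to $u$.

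Every vertex is charged at most four times, so Theorem~\ref{t:chen} finishes the proof.
\end{proof}

\subsection{Exclusive tests}

We use a family of codes due to Graham and Sloane \cite{GS}. Identify an $s$-element set with $\Z_s$, sort its $k$-element subsets by their sums, and take a largest class. Two sets with the same sum cannot differ in exactly one element. So we obtain at least $\binom{s}{k}/s$ sets of size $k$, any two of which have a union of size at least $k+2$. Call this family a \emph{$k$-code} on the given set.

\begin{proof}[Proof of Theorem~\ref{t:tests}]
We first define the tests. Let $\mathsf A=\langle J_1\rangle$ and $\mathsf B=\langle J_2\rangle$. For $i\in[\Delta]$ put
\[
\mathsf F^0_i=\langle J_0\setminus\{i\}\rangle,\qquad \mathsf F^{k+1}_i=[\{\mathsf F^k_l:l\neq i\}].
\]
The $\Delta+2$ tests $\mathsf A,\mathsf B,\mathsf F^3_1,\dots,\mathsf F^3_\Delta$ are called \emph{basic}. Let $\fT_1$ consist of the tests
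\[
\big[\{\mathsf A,\mathsf B\}\cup\{\mathsf F^3_i:i\in S\}\big],
\]
where $S$ ranges over a $(\Delta-3)$-code on $[\Delta]$. Let $\fT_{k+1}$ consist of the tests $[S]$, where $S$ ranges over a $(\Delta-1)$-code on $\fT_k$. We have $|\fT_1|\geq(\Delta-1)(\Delta-2)/6\geq\Delta+2$. If $s=|\fT_k|\geq\Delta+2$, then
\[
|\fT_{k+1}|\geq\tbinom{s}{\Delta-1}/s\geq\tbinom{s}{3}/s>s .
\]
So we can take $\fT=\fT_k$ for some $k\geq2$ with $|\fT_k|\geq m$.

Now let $\fG$ be a $\Delta$-regular Borel forest. Take $D$ and $c$ from Lemma~\ref{l:saturated}, and let $(I_j)_{j\in J_0}$ be the color classes of $c$. An induction on $k$ shows that
\begin{equation}\label{e:clean}
\text{if $\dist(x,D)>k$ and $x$ passes $\mathsf F^k_i$, then $c(x)=i$ and $x\in S_k$.}
\end{equation}
Let $Z$ be the union of $S_3$ and the balls of radius $5$ around the points of $D$. By \eqref{e:clean}, $Z$ contains every vertex that passes some $\mathsf F^3_i$. The balls are pairwise disjoint and non-adjacent, so $\fG\restriction Z$ has a Borel coloring with the colors $1,\dots,11$.

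Extend this coloring to a Borel maximal partial $(\Delta-1)$-coloring. Let $(I_j)_{j\in J_1}$ be its color classes, and let $A$ be the set of uncolored vertices. Each vertex of $A$ has at most one neighbor in $A$. We can therefore also extend the coloring of $Z$ in a second way: first color $A$ with $12$ and $13$, and then pass to a Borel maximal partial $(\Delta-1)$-coloring. Let $(I_j)_{j\in J_2}$ be its color classes, and let $B$ be the set of uncolored vertices. This defines the frame.

The sets $Z$, $A$ and $B$ are pairwise disjoint, and $A$ and $B$ are the sets of vertices passing $\mathsf A$ and $\mathsf B$. By \eqref{e:clean}, a vertex at distance more than $3$ from $D$ passes at most one basic test. Also, each vertex of $A\cup B$ has neighbors of all the colors $12,\dots,\Delta-1$ in the corresponding coloring, and these neighbors are not in $Z$. Thus
\begin{equation}\label{e:twelve}
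\text{every vertex of $A\cup B$ has at most $12$ neighbors in $Z$.}
\end{equation}

Let $U_k$ be the set of vertices that pass a test from $\fT_k$. A vertex $x\in U_1$ has a neighbor in $A$, so all its neighbors are at distance at least $4$ from $D$. Each of them therefore passes at most one basic test. Two different tests from $\fT_1$ involve at least $\Delta+1$ basic tests between them, so $x$ passes only one test from $\fT_1$. In the same way, if no vertex passes two tests from $\fT_k$, then no vertex passes two tests from $\fT_{k+1}$. This proves (1). It also shows that
\begin{equation}\label{e:down}
\text{every vertex of $U_{k+1}$ has at least $\Delta-1$ neighbors in $U_k$.}
\end{equation}

A vertex of $U_1$ has at least $\Delta-3\geq13$ neighbors in $Z$, so $U_1\cap(A\cup B)=\emptyset$ by \eqref{e:twelve}. A vertex of $U_1$ also has two neighbors in $A\cup B$, so it has at most $\Delta-2$ neighbors in $U_1$. By \eqref{e:down}, $U_1\cap U_2=\emptyset$. Again by \eqref{e:down}, a vertex of $U_{k+1}\cap U_{k+2}$ would have a neighbor in $U_k\cap U_{k+1}$. Hence $U_k\cap U_{k+1}=\emptyset$ for all $k\geq1$. Together with \eqref{e:down} this gives (2) for every $k\geq2$.
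\end{proof}

\section{Marks' technique with prescribed lists}\label{s:marks}

The proposition in this section is an adaptation of the main lemma of \cite{Mar16}, and its proof follows Marks' argument. We need an arbitrary Borel forest as the source, and we need the set to be avoided to vary from vertex to vertex.

Let $\Gamma=\langle\alpha_1,\dots,\alpha_\Delta\mid\alpha_1^2=\dots=\alpha_\Delta^2=1\rangle$, viewed as the $\Delta$-regular tree with edges $\{\gamma,\gamma\alpha_i\}$. Let $\Gamma_i$ be the set of reduced words that begin with $\alpha_i$. The group $\Gamma$ acts on
\[
Y=\{y\in(\N^\N)^\Gamma: y(\gamma)(0)\neq y(\gamma\alpha_i)(0)\text{ for all }\gamma\text{ and }i\}
\]
by $(\gamma\cdot y)(\delta)=y(\gamma^{-1}\delta)$. Let $\fY$ be the graph on the free part of this action that joins $y$ to each $\alpha_i\cdot y$. It is a $\Delta$-regular Borel forest. In the language of \cite{BCG24} it is a homomorphism graph, whose target is the graph on $\N^\N$ joining sequences with different first entries.

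Suppose that the edges of a forest are properly colored by $[\Delta]$. A \emph{gap} is a pair $(x,i)$ such that no edge at $x$ has color $i$.

\begin{proposition}\label{p:marks}
Let $(I_j)_{j\in J}$ be a frame on $\fY$. Let $\fK$ be a Borel forest with a Borel proper edge coloring by $[\Delta]$, and let $s$ be a Borel map from its gaps to $J$. Then there is a Borel homomorphism $f:\fK\to\fY$ such that $f(x)\notin I_{s(x,i)}$ for every gap $(x,i)$.
\end{proposition}

The games may produce points outside the free part. These are handled as in \cite{Mar16,BCG24}.

\begin{lemma}\label{l:nonfree}
There is a Borel map $\pi:Y\setminus V(\fY)\to[\Delta]$ such that $\pi(y)=i$ implies $\pi(\alpha_i\cdot y)\neq i$, and every forward orbit of the map $y\mapsto\alpha_{\pi(y)}\cdot y$ is finite.
\end{lemma}

\begin{proof}
Consider the multigraph on $Y\setminus V(\fY)$ with an edge of color $i$ between $y$ and $\alpha_i\cdot y$. It has no loops, and each of its components contains a cycle, possibly of length two. By \cite[Lemma 7.3]{KM04} there is a Borel maximal family of vertex-disjoint cycles. Orient each of them cyclically in a Borel way. On these cycles, let $\pi$ be the color of the outgoing edge. Elsewhere, let $\pi(y)$ be the least color of an edge that leads closer to their union.
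\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:marks}]
For $i\in[\Delta]$ and $j\in J$ let $W_{i,j}=I_j\cup\pi^{-1}(i)$. This Borel set never contains both $y$ and $\alpha_i\cdot y$.

For $n\in\N$ we define a game $\mathbb G(i,j,n)$ in which Alice and Bob build a point $y\in Y$ with $y(1)(0)=n$. The \emph{time} of the entry $y(\gamma)(k)$ is $|\gamma|+k$. In round $t\geq1$, Bob fills in the entries of time $t$ with $\gamma\in\Gamma_i$, and then Alice fills in the other entries of time $t$. A move is legal if each new entry $y(\gamma)(0)$ differs from the corresponding entry at the neighbor of $\gamma$ closer to $1$. Alice wins if $y\in W_{i,j}$.

\begin{claim}
For fixed $i$ and $j$, Alice has a winning strategy in $\mathbb G(i,j,n)$ for at most one $n$.
\end{claim}

\begin{proof}
Suppose that she has one for $n$ and one for $n'\neq n$. Put $y(1)(0)=n$ and $y(\alpha_i)(0)=n'$. Use the first strategy to build $y$ on $\Gamma\setminus\Gamma_i$. Use the second to build $\alpha_i\cdot y$ on $\Gamma\setminus\Gamma_i$, that is, to build $y$ on $\Gamma_i$. Bob's entries of time $t$ in either game are entries of time $t-1$ on Alice's side of the other game. So the two runs can be carried out together, and all moves are legal. Then $y$ and $\alpha_i\cdot y$ both lie in $W_{i,j}$, a contradiction.
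\end{proof}

By Borel determinacy \cite{Martin}, there is $n_0$ such that Bob has a winning strategy in $\mathbb G(i,j,n)$ for all $i$, $j$ and $n\geq n_0$. Fix these countably many strategies. Fix also a Borel injection $\lambda:V(\fK)\to\N^\N$ such that $x\mapsto\lambda(x)(0)$ is a proper coloring with values at least $n_0$.

Let $x\in V(\fK)$. We define $y=f(x)$ as follows. Reading the colors along paths from $x$ identifies the component of $x$ with a subtree $K_x\subseteq\Gamma$. If $\gamma\in K_x$ corresponds to the vertex $z$, put $y(\gamma)=\lambda(z)$. The rest of $\Gamma$ is the disjoint union of the branches $\gamma\Gamma_i$, where $\gamma\in K_x$ corresponds to $z$ and $(z,i)$ is a gap. Fill in such a branch by Bob's strategy in $\mathbb G(i,s(z,i),\lambda(z)(0))$, played on $\gamma^{-1}\cdot y$, treating all entries outside the branch as Alice's moves.

This is a well-founded recursion. Indeed, the strategy that fills in $y(\delta)(k)$ only consults entries $y(\delta')(k')$ with $\dist(\gamma,\delta')+k'<\dist(\gamma,\delta)+k$, and for these
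\[
\dist(K_x,\delta')+k'<\dist(K_x,\delta)+k .
\]
All moves are legal, since first entries at adjacent vertices differ both inside $K_x$ and along the edges of each branch, including the edge that attaches it.

The map $f:V(\fK)\to Y$ is Borel. The construction does not depend on the choice of $x$ within its component, so $f(x')=\alpha_i\cdot f(x)$ whenever $xx'$ is an edge of color $i$. Since Bob's strategies are winning, $f(x)\notin W_{i,s(x,i)}$ for every gap $(x,i)$.

It remains to see that $f(x)$ is in the free part. Suppose it is not. Then for every $z$ in the component of $x$, the color $\pi(f(z))$ is defined and occurs on an edge at $z$. Following these edges from $x$ gives an infinite walk $x=z_0,z_1,\dots$ in $\fK$. By Lemma~\ref{l:nonfree} it never backtracks, so the $z_k$ are distinct. As $f(z_k)(1)=\lambda(z_k)$, the points $f(z_k)$ are distinct as well. This contradicts the finiteness of forward orbits in Lemma~\ref{l:nonfree}.
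\end{proof}

\section{Applications}\label{s:app}

\subsection{Universality of homomorphism problems}

\begin{proof}[Proof of Theorem~\ref{t:universal}]
Let $\Pi$ have degree bound $d$, inputs $\Sigma$ and outputs $O$. The \emph{kind} of a vertex of an instance is the pair $\kappa=(\sigma,P)$ formed by its input and its set of ports.

For each kind $\kappa=(\sigma,P)$ we define a tree $C_\kappa$, the \emph{comb}. It consists of a path $s_0,\dots,s_{|P|}$, the \emph{spine}, and one \emph{tooth} for each port in $P$; the $k$-th tooth is a leaf attached to $s_k$. Combs of different kinds are disjoint. Let $\val(v)$ be the degree of $v$ in its comb if $v$ is on a spine, and let $\val(v)=2$ if $v$ is a tooth. Thus $\val(v)\leq3$.

Take a sufficiently large set $\fT$ of tests from Theorem~\ref{t:tests}. Assign to the vertices $v$ of all the combs pairwise disjoint sets $\fT_v\subseteq\fT$ with $|\fT_v|=\Delta-\val(v)$. The \emph{decorated comb} $\widehat C_\kappa$ is obtained from $C_\kappa$ by joining each vertex $v$ to the roots of the trees of the tests in $\fT_v$.

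We use the label set $2^J\times O$. A decorated comb is regarded as a pattern by requiring, at each leaf $\langle S\rangle$ of its tests, that the first coordinate of the label is disjoint from $S$. We forbid the following patterns.
\begin{enumerate}
\item[(P1)] For each $j\in J$, an edge such that $j$ belongs to the first coordinate of the label at both ends.
\item[(P2)] For each star that is not allowed, and each choice of kinds for the neighbors that is consistent with it, the following tree. Take a decorated comb for the center and one for each neighbor, and join their teeth as the ports of the star dictate. At the vertex $s_0$ of each of these combs, require the second coordinate of the label to be the output listed in the star.
\end{enumerate}
Let $H$ be the graph given by Lemma~\ref{l:dual}, so $\chi(H)\leq\Delta+1$. Label the vertices of $K_{\Delta-1}$ with first coordinates $\{j\}$ for the different $j\in J_1$. No vertex passes $\langle J_1\rangle$, so this labeling avoids all the patterns. Hence $H$ contains $K_{\Delta-1}$.

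\medskip\noindent\emph{If $\Pi$ is Borel solvable, then $H\in\Tar$.} Let $\fG$ be a $\Delta$-regular Borel forest. Take the frame and the set $U$ from Theorem~\ref{t:tests}. Say that $x$ has \emph{role} $v$ if every test in $\fT_v$ is passed by a neighbor of $x$. Such a vertex has at least $\Delta-\val(v)\geq\Delta-3$ neighbors in $U$, so it is not in $U$. It has no second role, because $2(\Delta-3)>\Delta$. Since vertices with roles lie outside $U$,
\begin{equation}\label{e:roles}
\text{a vertex with role $v$ has at most $\val(v)$ neighbors that have a role.}
\end{equation}

A \emph{copy} of kind $\kappa$ is a homomorphism $g:C_\kappa\to\fG$ such that $g(v)$ has role $v$ for every $v$. Copies are injective. By \eqref{e:roles}, if $v$ is on the spine, then the only neighbors of $g(v)$ with roles are the images of the neighbors of $v$. So a copy is determined by the image of any one spine vertex, and different copies have disjoint spines.

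Call a tooth of a copy \emph{matched} if it is adjacent to a tooth of some copy. By \eqref{e:roles}, a matched tooth has exactly two neighbors with roles, one on a spine and one a tooth. So it belongs to only one copy and is matched to only one tooth.

Form a Borel graph whose vertices are the copies, with an edge for each matched pair of teeth. It arises from a subgraph of $\fG$ by contracting disjoint finite subtrees, so it is a forest. Give each copy the input of its kind, and let the teeth determine the ports. For each unmatched tooth of a copy, attach a new leaf to the copy at the corresponding port, with an arbitrary input and port of its own. The result is an instance of $\Pi$, and we fix a Borel solution.

Label $x\in V(\fG)$ by $(\{j:x\in I_j\},o)$, where $o$ is the output of the copy $g$ if $x=g(s_0)$, and a fixed output if there is no such copy. This labeling avoids (P1). An occurrence of a pattern from (P2) would exhibit a copy with all its teeth matched whose star is not allowed. So the labeling avoids (P2) too, and $\fG$ has a Borel homomorphism to $H$.

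\medskip\noindent\emph{If $H\in\Tar$, then $\Pi$ is Borel solvable.} Fix a Borel labeling of $\fY$ that avoids the patterns. Let $I_j$ be the set of vertices whose label contains $j$ in its first coordinate. By (P1), these sets form a frame.

Given an instance of $\Pi$, replace each vertex by a decorated comb of its kind, and each edge by an edge between the corresponding teeth. This gives a Borel forest $\fK$ with degrees at most $\Delta$. Give color $1$ to the edges between teeth, color $2$ to the edges from spines to teeth, and the colors $3$ and $4$ alternately along the spines. Extending greedily over the finite trees of the tests, we get a Borel proper edge coloring by $[\Delta]$.

Each leaf $\langle S\rangle$ of a test has $\Delta-1\geq|S|$ gaps. Choose a Borel map $s$ on the gaps that takes every value in $S$ at each such leaf. Let $f:\fK\to\fY$ be given by Proposition~\ref{p:marks}. Assign to each vertex of the instance the second coordinate of the label of $f(s_0)$, where $s_0$ is taken from its comb. If some star were not allowed, then a restriction of $f$ would be an occurrence of a pattern from (P2). So this assignment is a Borel solution.
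\end{proof}

\subsection{Complexity of the homomorphism problem}

To prove Theorem~\ref{t:main} we construct suitable local problems from tilings. A \emph{tile system} consists of a finite set $T$, horizontal and vertical matching relations on $T$, an origin tile, and two subsets $T_{\rm out},T_{\rm in}\subseteq T$. A \emph{tiling} is a map $\tau:\N^2\to T$ that respects the matching relations and has the origin tile at $(0,0)$.

A tiling defines a directed graph $D_\tau$ whose vertices are the columns and the rows of $\N^2$. There is an arc from column $i$ to row $j$ if $\tau(i,j)\in T_{\rm out}$, and an arc from row $j$ to column $i$ if $\tau(i,j)\in T_{\rm in}$. Call $\tau$ \emph{well-founded} if $D_\tau$ has no infinite directed walk.

\begin{lemma}\label{l:tiles}
The set of tile systems that have a well-founded tiling is $\Sigma^1_2$-hard.
\end{lemma}

\begin{proof}
Let $Q\subseteq\N$ be $\Sigma^1_2$. There are trees $R_{e,r}\subseteq\N^{<\N}$, uniformly computable from $e\in\N$ and $r\in2^\N$, such that $e\in Q$ if and only if $R_{e,r}$ is well-founded for some $r$.

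Given $e$, build a Turing machine with a one-way infinite tape that runs forever on blank input. Its only nondeterministic steps are to guess the successive bits of $r$. It enumerates the pairs $(i,i')$ of codes of a node of $R_{e,r}$ and one of its children. For each pair it puts a first marker on cell $i$ and a second marker on cell $i'$, enters a special state for one step, and then removes the markers.

Apply the standard encoding of computations by tilings of the quadrant with an origin constraint (see \cite{Wang,Harel}), passing the current state along each row. Tilings then correspond to runs, and the tile at $(i,j)$ records the content of cell $i$ and the state at time $j$. Let $T_{\rm out}$ consist of the tiles showing the special state and the first marker, and $T_{\rm in}$ of those showing the special state and the second marker. Walks of length two between columns in $D_\tau$ are then exactly the steps from a node of $R_{e,r}$ to a child.
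\end{proof}

\begin{proposition}\label{p:lcl}
Given a tile system, one can compute a local problem $\Pi$ that is Borel solvable if and only if the system has a well-founded tiling.
\end{proposition}

The difficulty is that a forest contains no grid. A solution will be asked to supply coordinates, which on an arbitrary instance it can do by using distances to two marked sets. On one particular instance, Baire category will force the outputs to descend to a true grid.

\paragraph{The problem.} There are ten ports, named $s^+$ and $s^-$ for $s\in\{\gt,\gu,\gm,\gE,\gN\}$. An \emph{$s$-edge from $x$ to $x'$} is an edge with port $s^+$ at $x$ and $s^-$ at $x'$. An instance may contain other edges too. The input of a vertex says whether it is \emph{left-marked} and whether it is \emph{bottom-marked}, and it gives a \emph{mode} in $\{1,2,3,4\}$ and a \emph{digit} in $\Z_3$. The output consists of two \emph{coordinates} $a,b\in\Z_5\cup\{\infty\}$, a tile, a \emph{value} $v\in\Z_3$, and some auxiliary bits.

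The auxiliary bits implement a device from \cite{WeiH}. Consider a set of $s$-edges, for a single $s$, specified by a condition on the inputs and outputs at their ends. Its components, including single vertices, are directed paths, which we call \emph{lines}. Let $P$ and $Q$ be properties of stars. None of these conditions is to involve the auxiliary bits. We write
\[
\text{``every line meeting $Q$ meets $P$''}
\]
as shorthand for the following local rules about two new bits, a \emph{flag} and a \emph{parity}. The flag is constant on lines and equals $1$ on $Q$. If a flagged vertex outside $P$ has a successor on its line, then the two have different parities.

If the quoted statement is true, then these bits can be chosen in a Borel way. Flag the lines that meet $P$. On such a line use the parity of the distance to the first vertex of $P$ at or after the given one or, if there is none, the parity of the distance from the last vertex of $P$. Conversely, under these rules the parity alternates along any line that meets $Q$ but not $P$.

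The first rule of $\Pi$ is the following.
\begin{enumerate}
\item[(R1)] The coordinates and the tile agree at the ends of every $\gt$-edge. Along any edge, each coordinate is either $\infty$ at both ends, or is finite at both ends and changes by $0$ or $\pm1$. Left-marked vertices have $a=0$, bottom-marked vertices have $b=0$, and vertices with both marks carry the origin tile.
\end{enumerate}
The other rules apply only where $a$ and $b$ are both finite, which by (R1) is a union of components.
\begin{enumerate}
\item[(R2)] If $(a,b)$ increases by $(1,0)$ along an edge, then the two tiles match horizontally. If it increases by $(0,1)$, then they match vertically.
\item[(R3)] Every line of $\gt$-edges meets a vertex $x$ that is left-marked or has a neighbor $x'$ with $a(x')=a(x)-1$. The same holds with the bottom mark and $b$.
\end{enumerate}
A $\gu$-edge is \emph{good} if its ends have the same coordinates and the same mode. An $\gm$-edge from $x$ to $x'$ is a \emph{move} in the following cases.
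\[
\begin{array}{c|l|l}
\text{modes of }x,x' & \text{condition} & \text{type}\\ \hline
1,1 & a(x')=a(x)-1 & \text{counted}\\
2,2 & b(x')=b(x)-1 & \text{counted}\\
3,3 & a(x')=a(x) & \text{idle}\\
4,4 & b(x')=b(x) & \text{idle}\\
3,4 & \text{equal coordinates, and the tile of $x$ is in }T_{\rm out} & \text{counted}\\
4,3 & \text{equal coordinates, and the tile of $x$ is in }T_{\rm in} & \text{counted}
\end{array}
\]
An idle move is \emph{correct} if $v(x)=v(x')$. A counted move is \emph{correct} if $v(x)=v(x')+\operatorname{digit}(x)$.
\begin{enumerate}
\item[(R4)] The value is constant along good $\gu$-edges. Every line of good $\gu$-edges that meets the source of a move meets the source of a correct move.
\end{enumerate}

\begin{lemma}\label{l:yes}
If there is a well-founded tiling $\tau$, then $\Pi$ is Borel solvable.
\end{lemma}

\begin{proof}
Fix an instance. Let $i(x)$ be the least number of edges other than $\gt$-edges on a path from $x$ to a left-marked vertex, with $i(x)=\infty$ if there is no such path. Define $j(x)$ in the same way from the bottom mark. Let $a$ and $b$ be $i$ and $j$ modulo $5$, or $\infty$ where these are infinite. Use the tile $\tau(i(x),j(x))$ where it is defined, and a fixed tile elsewhere. Along any edge $i$ and $j$ change by at most one, so their changes can be read from $a$ and $b$. Rules (R1)--(R3) follow.

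For (R4), work where $i$ and $j$ are finite. Assign to each vertex $x$ a countable ordinal $\rho(x)$. In modes $1,2,3,4$ it is, respectively, $i(x)$, $j(x)$, the rank of column $i(x)$ in $D_\tau$, and the rank of row $j(x)$ in $D_\tau$. Then $\rho$ is constant on lines of good $\gu$-edges, is preserved by idle moves, and strictly decreases along counted moves. For such a line $\ell$, let $h(\ell)$ be the least number of idle moves needed to get from $\ell$ to a line containing the source of a counted move. Here we may travel freely within lines.

If $h(\ell)=\infty$, put $v(\ell)=0$. All moves from such a line are idle and lead to lines of the same sort, so they are correct. Define $v$ on the other lines by recursion on $(\rho,h)$ in the lexicographic order, ordering $\Z_3$ as $0<1<2$. If $h(\ell)=0$, let $v(\ell)$ be the least value that makes some counted move from $\ell$ correct. If $0<h(\ell)<\infty$, let $v(\ell)$ be the least value that makes some idle move from $\ell$ to a line with smaller $h$ correct. The recursion has countable length, and each step quantifies over countably many neighbors. So $v$ is Borel, and (R4) can be satisfied.
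\end{proof}

\paragraph{The hard instance.} Let $\Lambda$ be the free group on $\gt,\gu,\gm,\gE,\gN$, and let $F$ be the free part of the shift action of $\Lambda$ on $2^\Lambda$. This is a dense $G_\delta$ set. We call the points of $\N^2$ \emph{cells}. An \emph{itinerary} is a sequence $\omega=(g_k,q_k)_{k\in\N}$ of cells and modes in which consecutive cells are equal or adjacent in the grid. Let $\Omega$ be the space of itineraries, and put
\[
L=\Omega\times\N\times\Z_3^\N,\qquad X=\N^2\times L^\Z\times F .
\]
Let $\theta_k$ be the map on $\Z_3^\N$ that adds $1$ modulo $3^k$ to the number with ternary digits $\xi_0,\dots,\xi_{k-1}$, and keeps the other digits. It has order $3^k$, and its orbits consist of the sequences that agree from position $k$ on.

Consider a point $x=(g,z,y)\in X$ with $z(0)=(\omega,k,\xi)$ and $\omega=(g_l,q_l)_l$. It is left-marked if $g$ is in column $0$, and bottom-marked if $g$ is in row $0$. Its mode is $q_k$ and its digit is $\xi_k$. Call $x$ \emph{active} if $g=g_k$. Each generator defines a partial Borel injection of $X$, which acts on $y$ by the shift and on $(g,z)$ as follows:
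\begin{itemize}
\item $\gt$ shifts the sequence $z$ by one step;
\item $\gE$ and $\gN$ add $(1,0)$ and $(0,1)$ to $g$;
\item $\gu$ is defined on active points, and replaces $\xi$ by $\theta_k(\xi)$;
\item $\gm$ is defined on active points, and replaces $k$ by $k+1$ and $g$ by $g_{k+1}$.
\end{itemize}
Put an $s$-edge from $x$ to $s(x)$ whenever the latter is defined. The resulting graph is acyclic because $\Lambda$ acts freely on $F$. So $X$ is an instance of $\Pi$.

For category arguments we give $\Omega$ the \emph{discrete} topology, as in Friedman's work on Borel diagonalization \cite{Fri}. All other factors keep their usual topologies. The product topology on $X$ is then completely metrizable, though not separable. Borel sets have the Baire property in it, and the five generators are homeomorphisms between clopen sets. We will use the following form of the zero-one law.

\begin{lemma}\label{l:mixing}
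Let $E$ be completely metrizable, let $\theta$ be a homeomorphism of $E$ of finite order, and let $1\neq\lambda\in\Lambda$. Let $f$ be a Borel function on $E\times F$ with finitely many values that is invariant under $\theta\times\lambda$ on a comeager set. Then there is a $\theta$-invariant locally constant function $\bar f$, defined on a $\theta$-invariant dense open subset of $E$, such that $f(e,y)=\bar f(e)$ for comeager many $(e,y)$.
\end{lemma}

\begin{proof}
Call a nonempty open box $U\times V$ \emph{homogeneous} if $f$ is constant on a comeager subset of it. The union of the homogeneous boxes is dense, and $\theta\times\lambda$ maps homogeneous boxes to homogeneous boxes with the same value.

Let $U\times V$ and $U'\times V'$ be homogeneous, and suppose $\theta^lU\cap U'\neq\emptyset$. For all large $n$ we have $\lambda^nV\cap V'\neq\emptyset$. Taking such an $n$ congruent to $l$ modulo the order of $\theta$, we see that the two boxes have the same value. So we may define $\bar f$ on each such $U$ to be the value of the box. By the Banach category theorem, $f(e,y)=\bar f(e)$ on a comeager set.
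\end{proof}

\begin{lemma}\label{l:no}
If the instance $X$ has a Borel solution, then there is a well-founded tiling.
\end{lemma}

\begin{proof}
Fix a Borel solution. For each cell $g$, both $\gt$ and $\gt^2$ act topologically transitively on $\{g\}\times L^\Z\times F$, since they act as products of mixing shifts. So Borel functions with finitely many values that are invariant under either map are generically constant there. By (R1), there is a comeager set $X'\subseteq X$, a union of components, on which the coordinates and the tile depend only on the cell. Denote them by $a(g)$, $b(g)$ and $\tau(g)$. The coordinates are finite, as the grid is connected and contains marked cells.

For an itinerary $\omega$ let
\[
X_k=\{(g_k,z,y)\in X: z(0)=(\omega,k,\xi)\text{ for some }\xi\}.
\]
This is a nonempty clopen set, and $\gm$ maps $X_k$ onto $X_{k+1}$. Either all or none of the $\gm$-edges leaving $X_k\cap X'$ are moves, and if they are, they have the same type. This depends only on $(g_k,q_k)$ and $(g_{k+1},q_{k+1})$, so we may speak of the $k$-th step of $\omega$ being a counted or an idle move.

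\begin{claim}\label{cl:walk}
There is no itinerary in which all steps are moves and infinitely many are counted.
\end{claim}

\begin{proof}
Suppose that $\omega$ is one. Let $\varepsilon_k=1$ if its $k$-th step is counted, and $\varepsilon_k=0$ otherwise. Identify each $X_k$ with $E\times F$, where $E=\Z_3^\N\times L^{\Z\setminus\{0\}}$, and let $\xi$ denote the first coordinate on $E$. Then $\gm:X_k\to X_{k+1}$ is the identity on $E$, and $\gu$ acts on $X_k$ as $\theta_k\times\gu$.

All $\gu$-edges in $X_k\cap X'$ are good. By (R4) and Lemma~\ref{l:mixing}, the value $v$ agrees generically on $X_k$ with a $\theta_k$-invariant locally constant function $v_k$ on a dense open subset of $E$. We claim that
\begin{equation}\label{e:tsirelson}
v_k=v_{k+1}+\varepsilon_k\xi_k
\end{equation}
wherever both sides are defined.

The set $U\subseteq E$ where both sides are defined and differ is open. It is $\theta_k$-invariant, because the orbits of $\theta_{k+1}$ contain those of $\theta_k$. Suppose $U\neq\emptyset$. For comeager many points of $U\times F\subseteq X_k$, the line of $\gu$-edges through the point contains sources of moves, but no source of a correct move. So the parity bit of (R4) alternates along it. Apply Lemma~\ref{l:mixing} to this bit and $\theta_k^2\times\gu^2$. It shows that on $U\times F$ the bit is generically a $\theta_k^2$-invariant function of the point of $U$. As $\theta_k$ has odd order, this function is $\theta_k$-invariant, which contradicts the alternation. This proves \eqref{e:tsirelson}.

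Hence for every $k$, on a dense open subset of $E$,
\[
v_0=\varepsilon_0\xi_0+\dots+\varepsilon_k\xi_k+v_{k+1}.
\]
Take a basic open set on which $v_0$ is constant, and choose $k$ with $\varepsilon_k=1$ such that this set does not constrain $\xi_k$. Adding $1$ to $\xi_k$ is a homeomorphism that preserves this set and $v_{k+1}$. At a generic point of the set it therefore changes the right-hand side but not the left-hand side, a contradiction.
\end{proof}

Next we show that the coordinates are the true ones. Every cell $g$ outside column $0$ has an adjacent cell $g'$ with $a(g')=a(g)-1$. Otherwise the parity bit for $a$ in (R3) would alternate along all the lines of $\gt$-edges in $X'$ over $g$. It would then be $\gt^2$-invariant and hence generically constant, which is absurd. By Claim~\ref{cl:walk} in mode $1$, any walk that keeps taking such steps must reach column $0$.

The increments of $a$ along grid edges lie in $\{-1,0,1\}$. Their sum around a unit square is divisible by $5$, so it is $0$. Hence $a$ lifts to a function $\tilde a:\N^2\to\Z$ with these increments and $\tilde a(0,0)=0$. It vanishes on column $0$, so $\tilde a(i,j)\leq i$. On the other hand, a walk from $(i,j)$ to column $0$ as above has at least $i$ steps, and $\tilde a$ drops by one at each. So $\tilde a(i,j)=i$. In the same way, using mode $2$, we get $b(i,j)\equiv j\pmod 5$.

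By (R1) and (R2), $\tau$ is a tiling. An infinite directed walk in $D_\tau$ would give an itinerary forbidden by Claim~\ref{cl:walk}. Indeed, we can travel along each of its columns in mode $3$ and along each of its rows in mode $4$ by idle moves. We change mode by a counted move at the cell that witnesses the next arc. So $\tau$ is well-founded.
\end{proof}

Lemmas~\ref{l:yes} and~\ref{l:no} prove Proposition~\ref{p:lcl}. Equation \eqref{e:tsirelson} is a category analogue of Tsirelson's equation in discrete time, which is well known to have no strong solution \cite{Yor}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Hardness follows by composing the reductions in Lemma~\ref{l:tiles}, Proposition~\ref{p:lcl} and Theorem~\ref{t:universal}.

For the upper bound, consider the $\Delta$-regular subtrees of the Cayley graph of $\Z_2^{*(2\Delta-1)}$ that contain the identity and are injectively labeled by elements of $2^\N$. Join two of them if one is obtained from the other by moving the root along an edge. This is an arithmetically defined $\Delta$-regular Borel forest $\mathcal U$. Every $\Delta$-regular Borel forest has a Borel proper edge coloring with $2\Delta-1$ colors and a Borel injection of its vertices into $2^\N$, so it has a Borel homomorphism to $\mathcal U$. Thus $H\in\Tar$ if and only if some real codes a Borel homomorphism from $\mathcal U$ to $H$. Being such a code is a $\Pi^1_1$ property, so $\Tar$ is $\Sigma^1_2$.
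\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:zfc}]
The reductions above are algorithms whose correctness has been proved in ZFC. Apply them to the normal form of $\psi$. For the last assertion, let $\psi$ be a Rosser sentence for ZFC.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:measure}]
Take the class of graphs that contain $K_{\Delta-1}$. It includes all the graphs produced by Theorem~\ref{t:universal}. Bernshteyn \cite{Ber23} showed that Borel forests of maximum degree $\Delta$ have $\mu$-measurable colorings with $O(\Delta/\log\Delta)$ colors. For large $\Delta$ this is at most $\Delta-1$.
\end{proof}

\section{Remarks and further directions}\label{s:remarks}

The assumption $\Delta\geq16$ comes from Theorem~\ref{t:tests}, where we need room for two tests beyond the $\Delta$ given by a coloring. We have not tried to optimize the constant. The cubic case, which is the one singled out in \cite{WeiK}, seems to need a new idea: both the bound in Lemma~\ref{l:saturated} and the growth of the codes are useless when $\Delta=3$.

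\begin{question}
Is $\mathcal B_3$ undecidable? Is it $\Sigma^1_2$-complete?
\end{question}

The forest $\fY$ that witnesses our negative instances is not hyperfinite. It is asked in \cite{WeiK} whether hyperfinite forests have the same finite targets as all Borel forests.

\begin{question}
Does Theorem~\ref{t:main} hold for hyperfinite $\Delta$-regular Borel forests?
\end{question}

Finally, Corollary~\ref{c:measure} shows that our construction says nothing about measurable homomorphisms, and these cannot be controlled by Marks' games.

\begin{question}
Is it decidable whether a finite graph receives a factor of iid homomorphism from the $\Delta$-regular tree?
\end{question}

\end{document}
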